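\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,microtype,hyperref}

\title[Spectral gaps for forms on finite coverings]{Spectral gaps for forms on finite coverings of hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand*{\Z}{\mathbb Z}
\newcommand*{\R}{\mathbb R}
\newcommand*{\Hyp}{\mathbb H}
\newcommand*{\G}{\mathcal G}
\newcommand*{\Lb}{\mathcal L}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\begin{abstract}
We consider the finite coverings of a closed hyperbolic \(n\)-manifold which is three-dimensional or arithmetic of simplest type. We show that they always contain an infinite tower in which the positive spectrum of the Hodge Laplacian stays away from zero in all degrees. In particular such towers exist in every odd dimension, where congruence coverings fail. In each degree the gaps of the finite coverings accumulate at all points of an interval, and on coexact forms of degree \(1,\ldots,n-2\) they can be exponentially small in the volume. The proofs read off the gap from an Alexander matrix, which we are able to prescribe.
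\end{abstract}

\maketitle

\section{Introduction}

Let \(M\) be a closed hyperbolic manifold of dimension \(n\ge3\). For \(0\le p\le n-1\) write \(\lambda_p(M)\) for the smallest eigenvalue of the Hodge Laplacian on coexact \(p\)-forms. By the Hodge decomposition,
\[ \lambda(M)=\min_{0\le p\le n-1}\lambda_p(M) \]
is the smallest positive eigenvalue on forms of any degree. If \(M\) is oriented, the operator \(*d\) shows that \(\lambda_p(M)=\lambda_{n-1-p}(M)\).

How do these numbers behave in large finite coverings? For congruence coverings of arithmetic manifolds of simplest type, Bergeron and Clozel \cite{BC} proved a uniform lower bound for every \(p\ne\frac{n-1}{2}\). This takes care of even dimensions. In odd dimensions the middle degree is a true exception. There the coexact spectrum of \(\Hyp^n\) is \([0,\infty)\) \cite{Donnelly}, so that \(\lambda\) tends to zero whenever the injectivity radius tends to infinity. One is left with the following problem. \emph{For odd \(n\), is there an infinite family of closed hyperbolic \(n\)-manifolds on which \(\lambda\) has a positive lower bound? Can the family be arithmetic, or consist of coverings of a given manifold?} This is an instance of Sarnak's program \cite{Sarnak} of determining \emph{bass note spectra}, the closures of the sets of spectral gaps in families of locally symmetric spaces.

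The earlier results known to us all concern \(n=3\). Abdurrahman, Adve, Giri, Lowe and Zung \cite{AAGLZ} built hyperbolic homology spheres with a uniform bound on \(\lambda_1\), and hyperbolic manifolds with large Betti numbers and a uniform bound on \(\lambda\). Lin and Lipnowski \cite{LL} found arithmetic rational homology spheres with a uniform bound on \(\lambda_1\). Zung \cite{Zung} obtained rational homology spheres with a uniform bound on \(\lambda\) for metrics of bounded geometry. In all these works the manifolds are specially chosen. We solve the problem in every dimension, and in dimension three we solve it over every given manifold.

\begin{definition}
A closed connected hyperbolic \(n\)-manifold \(M\) with \(n\ge 3\) is \emph{admissible} if \(n=3\) or if \(M\) is arithmetic of simplest type.
\end{definition}

The second condition means that \(\pi_1M\) is commensurable with the integral orthogonal group of a quadratic form over a totally real number field which has signature \((n,1)\) at one real place and is definite at the others. Such manifolds exist in all dimensions. Here is our main result.

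\begin{theorem}\label{thm:main}
Every admissible manifold \(M\) has a tower of connected finite coverings \(M\leftarrow M^{(1)}\leftarrow M^{(2)}\leftarrow\cdots\) with
\[ \vol M^{(i)}\to\infty\quad\text{and}\quad \inf_i\lambda(M^{(i)})>0. \]
\end{theorem}

For odd \(n\) the injectivity radius in such a tower is necessarily bounded. If we let it grow, the gap has to close, but it can do so as slowly as we please.

\begin{corollary}\label{cor:slow}
Let \(M\) be admissible and let \(\varphi\colon(0,\infty)\to(0,\infty)\) tend to infinity. Then \(M\) has a tower of connected finite coverings \(M^{(i)}\) whose injectivity radii tend to infinity and which satisfy \(\lambda(M^{(i)})\ge1/\varphi(\vol M^{(i)})\).
\end{corollary}

Magee \cite{Magee} showed that the bass notes of arithmetic surfaces accumulate at every point of \([0,\frac14]\). We obtain an interval of limit points for forms of any degree, within the coverings of a single manifold.

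\begin{theorem}\label{thm:interval}
Let \(M\) be admissible and \(0\le p\le n-1\). There is \(\lambda_*>0\) such that for every \(\tau\in[0,\lambda_*]\) there are connected finite coverings \(M^{(i)}\to M\) with \(\vol M^{(i)}\to\infty\) and \(\lambda_p(M^{(i)})\to\tau\).
\end{theorem}

At the other extreme one can ask how fast the gap may close. For the finite coverings of a fixed closed hyperbolic manifold, Lipnowski and Stern \cite{LS} bounded \(1/\lambda_1\) exponentially in the volume and raised the question of a polynomial bound. Rudd \cite{Rudd} constructed hyperbolic \(3\)-manifolds with exponentially small \(\lambda_1\), but not as coverings of one manifold. It turns out that a polynomial bound fails over every admissible manifold.

\begin{theorem}\label{thm:exponential}
Let \(M\) be admissible and \(1\le p\le n-2\). There are \(\gamma>0\) and connected finite coverings \(M^{(i)}\to M\) with \(\vol M^{(i)}\to\infty\) and \(\lambda_p(M^{(i)})\le\exp(-\gamma\vol M^{(i)})\).
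\end{theorem}

We stress that these are statements about the positive spectrum. The Betti numbers in the tower of Theorem~\ref{thm:main} are unbounded, and our constants are not explicit.

The guiding idea is taken from Kammeyer's work \cite{Kammeyer} on cyclic coverings of knot complements; Lott \cite{Lott} has a related criterion for infinite cyclic coverings of mapping tori. Kammeyer shows that, up to bounded factors, the spectral gap is the smallest \emph{nonzero} absolute value of the reduced Alexander polynomial at an eigenvalue of the deck transformation. An eigenvalue close to a root thus makes the gap small, while an eigenvalue equal to a root does no harm. He then produces different kinds of shrinkage by prescribing the polynomial.

We carry out both steps for coverings obtained by cutting along several lifts of a hypersurface and regluing by a permutation \(P\). If the homology of the hypersurfaces injects into that of the manifold, duality reduces the Alexander matrix to copies of \(P-1\). When all cycles of \(P\) are short, each eigenvalue of \(P\) is equal to the root \(1\) or far from it, and there is still enough freedom to arrange the pieces along an expander graph. If we allow exactly one homological relation among the hypersurfaces, the Alexander matrix encodes a system of linear equations of our choice.

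The article is organized as follows. Section~\ref{sec:cut} describes the coverings and states the realization theorem behind all results above. In Section~\ref{sec:alexander} we compare spectral gaps with singular values of Alexander matrices. Section~\ref{sec:excursion} collects results on virtual retractions and uses them to find the required hypersurfaces. Section~\ref{sec:proof} contains the proofs of the realization theorem, of Theorem~\ref{thm:main} and of its corollary. In Section~\ref{sec:zoo} we deduce the other two theorems, return to knots and list some questions.

\section{Cut systems and wirings}\label{sec:cut}

Homology and cohomology have real coefficients unless we say otherwise. Differential forms are smooth and carry the \(L^2\)-norm. For a linear map \(F\) of Euclidean spaces, \(\sigma(F)\) denotes the smallest positive singular value, with the convention \(\sigma(0)=1\).

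\begin{definition}\label{def:cut}
Let \(0\le p\le\frac{n-1}{2}\) and \(k\in\{2,4\}\). A \emph{cut system of level \(p\) with \(k\) ports} over \(M\) consists of connected finite coverings \(M_1\to M_0\to M\) with \(M_0\) oriented, a closed connected oriented embedded hypersurface \(S\subset M_0\), distinct components \(S_1,\ldots,S_k\) of its preimage in \(M_1\) which map homeomorphically to \(S\), and a nonzero class \(c\in H_p(S)\). We identify each \(S_i\) with \(S\) and let \(\iota_j\colon H_j(S)^k\to H_j(M_1)\) be induced by the inclusions. We require that
\begin{enumerate}[(i)]
\item \(\iota_j\) is injective for \(j>p\),
\item the kernel of \(\iota_p\) is spanned by \((c,-c,\ldots,c,-c)\),
\item the intersection number \(c\cdot c\) in \(S\) vanishes if \(2p=n-1\).
\end{enumerate}
\end{definition}

Fix a cut system and a collar \(S\times[-2,2]\subset M_0\), which we lift to all coverings. Let \(X\) be \(M_1\) cut open along \(S_1,\ldots,S_k\). It is connected because the fundamental classes of the \(S_i\) are linearly independent. For each \(i\) it contains a \emph{positive} half collar \(S_i\times[0,2]\) and a \emph{negative} half collar \(S_i\times[-2,0]\).

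\begin{definition}
A \emph{wiring} is a finite nonempty set \(E\) together with a permutation \(P\) of the set \(\Pi=E\times\{1,\ldots,k\}\) of \emph{ports}. The cycles of \(P\) are called \emph{wires}. The manifold \(M_P\) is obtained from copies \(X_e\) of \(X\), one for each \(e\in E\), by gluing the positive half collar of each port \(h\) to the negative half collar of the port \(P(h)\) along \(S\times\{0\}\).
\end{definition}

This is a variant of the familiar method of gluing hyperbolic pieces along a graph, see for example \cite{GL}. Since all \(S_i\) lie over the same hypersurface, the maps \(X_e\to M_0\) fit together to a covering \(M_P\to M_0\). Its volume is \(|E|\vol M_1\).

We regard the wires as unknowns and the elements of \(E\) as equations. If \(y\) is a real function on the set of wires and \([e,i]\) is the wire through the port \((e,i)\), we set
\[ (Jy)(e)=\sum_{i=1}^k(-1)^{i-1}\,y([e,i]). \]
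For \(k=4\), every finite system of equations of the form \(y_1-y_2+y_3-y_4=0\), with repetitions of unknowns allowed, is the system \(Jy=0\) of a wiring. One only has to put the occurrences of each unknown in a cyclic order. The manifold \(M_P\) is connected unless the system splits into two parts without a common unknown. For \(k=2\), a wiring is a directed graph \(\G\) with edge set \(E\) and a cyclic order on the half edges at each vertex. The wires are the vertices and \(J\) is the incidence matrix, so that \(\sigma(J)^2\) is the first positive eigenvalue of the graph Laplacian. In this case we also write \(M_\G\) for \(M_P\). A covering of graphs, with the lifted directions and cyclic orders, induces a covering of manifolds.

The next two theorems together play the role that Levine's realization of Alexander polynomials plays in \cite{Kammeyer}. We write \(x\lesssim y\) if \(x\) is at most a constant times \(y\), and \(x\asymp y\) if \(x\lesssim y\lesssim x\). The constants may depend on the cut system and on a given bound for the lengths of the wires, but not on the wiring.

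\begin{theorem}\label{thm:existence}
Every admissible manifold has cut systems with two ports of every level \(0\le p\le\frac{n-1}{2}\), and with four ports of every level \(1\le p\le\frac{n-1}{2}\).
\end{theorem}

\begin{theorem}[Realization]\label{thm:realization}
For every cut system of level \(p\) there is \(a\in\{1,2\}\), with \(a=1\) unless \(2p=n-1\), such that wirings with wires of bounded length satisfy
\[ \lambda_p(M_P)\asymp\sigma(J)^{2a}\qquad\text{and}\qquad \lambda_j(M_P)\asymp1\quad\text{for } p<j<n-1-p. \]
\end{theorem}

\section{Spectral gaps and Alexander matrices}\label{sec:alexander}

Let \(r^\pm\colon H^j(X)\to H^j(S)^k\) be the restrictions to the positive and to the negative half collars. Choose inner products on \(H^j(X)\) and \(H^j(S)\) once and for all. Given a wiring, let \(P\) act on \(\R^\Pi\) by permuting the basis vectors, and apply \(r^\pm\) to each copy of \(X\).

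\begin{definition}
The \emph{\(j\)-th Alexander matrix} of the wiring is
\[ \Phi_j=Pr^+-r^-\colon\ H^j(X)\otimes\R^E\longrightarrow H^j(S)\otimes\R^\Pi. \]
\end{definition}

The following proposition is the analytic counterpart of the reduction to Alexander polynomials in \cite[Section~3]{Kammeyer}. The lower bound is a Mayer--Vietoris estimate of the kind used by McGowan \cite{McGowan}.

\begin{proposition}\label{prop:alexander}
For all wirings and \(0\le j\le n-1\) we have \(\lambda_j(M_P)\asymp\sigma(\Phi_j)^2\).
\end{proposition}

\begin{proof}
Write \(\Phi=\Phi_j\) and \(\sigma=\sigma(\Phi)\), so that \(\sigma\lesssim1\). The Hodge decomposition gives
\begin{equation}\label{eq:variational}
\lambda_j(M_P)^{-1/2}=\sup_{\omega}\ \inf_{d\eta=\omega}\frac{\|\eta\|}{\|\omega\|},
\end{equation}
where \(\omega\) runs through the nonzero exact \((j+1)\)-forms. We also use three consequences of Hodge theory on a compact manifold with boundary \cite{Schwarz}. Up to constant factors, an exact form has a primitive of at most the same norm, the norm of a closed form bounds the norm of its class, and a class has a representative of at most the same norm. The constants do not change when we take disjoint unions of isometric copies.

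Let \(U\subset M_P\) be the union of the collars \(S\times[-2,2]\) of the gluing hypersurfaces. Let \(W\) and \(W_0\) be the complements of the open collars \(S\times(-1,1)\) and \(S\times(-2,2)\), respectively. The components of \(U\), \(W\), \(W_0\) and \(U\cap W\) fall into finitely many isometry classes which do not depend on the wiring, and \(H^j(W)=H^j(W_0)=H^j(X)\otimes\R^E\). Let \(\chi\colon M_P\to[0,1]\) be a fixed smooth function of the collar coordinate which is \(1\) near \(S\times[-1,1]\) and \(0\) near \(W_0\).

For a closed \(j\)-form \(\beta\) on \(U\cap W\) let \(D\beta\in H^j(S)\otimes\R^\Pi\) be its class on the positive ends of the collars minus its class on the negative ends. Thus \(Dz=\Phi[z]\) for a closed form \(z\) on \(W\), and \(Du=0\) for a closed form \(u\) on \(U\). We can write
\begin{equation}\label{eq:decomposition}
\beta=u+\rho+d\psi,\qquad \|u\|+\|\psi\|+\|d\psi\|\lesssim\|\beta\|,\qquad\|\rho\|\lesssim\|D\beta\|,
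\end{equation}
with \(u\) closed on \(U\) and \(\rho\) closed on \(U\cap W\). Indeed, let \(u\) represent the class of \(\beta\) on the negative ends, and let \(\rho\) vanish on the negative ends and represent \(D\beta\) on the positive ones. Then \(\beta-u-\rho\) is exact.

For the lower bound let \(\omega=d\eta\) on \(M_P\). Choose primitives \(\xi_W\) and \(\xi_U\) of \(\omega\) on \(W\) and \(U\) of norm \(\lesssim\|\omega\|\). The vector
\[ D(\xi_W-\xi_U)=D(\xi_W-\eta)-D(\xi_U-\eta)=\Phi[\xi_W-\eta] \]
lies in the image of \(\Phi\) and has norm \(\lesssim\|\omega\|\). It therefore equals \(Dz\) for a closed form \(z\) on \(W\) with \(\|z\|\lesssim\|\omega\|/\sigma\). Apply \eqref{eq:decomposition} to \(\beta=\xi_W-\xi_U-z\), for which \(\rho=0\). The forms
\[ \xi_W-z-d(\chi\psi)\ \text{ on }W\qquad\text{and}\qquad\xi_U+u+d((1-\chi)\psi)\ \text{ on }U \]
agree on \(U\cap W\). They define a primitive of \(\omega\) of norm \(\lesssim\|\omega\|/\sigma\). By \eqref{eq:variational} we get \(\lambda_j(M_P)\gtrsim\sigma^2\).

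For the upper bound we may assume \(\Phi\ne0\), because \(\lambda_j(M_P)\le\lambda_j(M_0)\). Choose a unit vector \(\alpha\perp\ker\Phi\) with \(\|\Phi\alpha\|=\sigma\), represent it by a closed form \(z\) on \(W\), and apply \eqref{eq:decomposition} to \(\beta=z\). The forms
\[ z-d(\chi\psi)-\chi\rho\ \text{ on }W\qquad\text{and}\qquad u+d((1-\chi)\psi)+(1-\chi)\rho\ \text{ on }U \]
glue to a form \(\eta\) with \(\|d\eta\|=\|d\chi\wedge\rho\|\lesssim\sigma\). Let \(\eta'\) be any primitive of \(d\eta\). As \(\eta-\eta'\) is closed on \(M_P\), its class on \(W_0\) lies in \(\ker\Phi\). Hence \(\eta'\) is closed on \(W_0\) with class in \(\alpha+\ker\Phi\), and so \(\|\eta'\|\gtrsim1\). In particular \(d\eta\ne0\), and \eqref{eq:variational} yields \(\lambda_j(M_P)\lesssim\sigma^2\).
\end{proof}

In general little can be said about the maps \(r^\pm\). For a cut system, duality determines them up to a single real parameter. For \(\beta\in H^p(S)^k\) put \(\theta(\beta)=\sum_i(-1)^{i-1}\beta_i(c)\).

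\begin{lemma}\label{lem:boundary}
For \(p<j<n-1-p\) the maps \(r^+\) and \(r^-\) on \(H^j(X)\) are equal and surjective. In degree \(p\) one of the following holds.
\begin{enumerate}[(a)]
\item We have \(r^+=r^-\), and the image of this map is \(\ker\theta\).
\item We have \(2p=n-1\), and there is \(t\in\R\) such that the image of \((r^-,r^+)\) consists of the pairs
\[ \bigl(\beta,\ \beta+v\,(f,-f,\ldots,f,-f)\bigr)\quad\text{with } v\in\R \text{ and }\theta(\beta)=tv. \]
Here \(f\in H^p(S)\) is the Poincar\'e dual of \(c\), so that \(f\ne0\) and \(f(c)=0\).
\end{enumerate}
\end{lemma}

\begin{proof}
Call \(r^+\alpha-r^-\alpha\) the jump of \(\alpha\in H^j(X)\). By the Mayer--Vietoris sequence, the classes without jump are those restricted from \(M_1\). So \(r^-\) maps them onto the annihilator of \(\ker\iota_j\). This annihilator is \(H^j(S)^k\) for \(j>p\) and \(\ker\theta\) for \(j=p\).

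For \(\alpha\in H^j(X)\) and \(\alpha'\in H^{n-1-j}(M_1)\), Stokes' theorem on \(X\) gives
\[ \sum_{i=1}^k\int_{S_i}(r^+\alpha-r^-\alpha)_i\wedge\alpha'=0. \]
Thus the Poincar\'e dual of the jump lies in \(\ker\iota_{n-1-j}\). If \(j<n-1-p\), all jumps vanish. This proves the first assertion, and it proves (a) when \(2p<n-1\). If \(j=p=\frac{n-1}{2}\), every jump is a multiple of \((f,-f,\ldots,f,-f)\). Either all jumps vanish and (a) holds, or some class \(w\) has exactly this jump and (b) holds with \(t=\theta(r^-w)\).
\end{proof}

\section{An excursion to virtual retractions}\label{sec:excursion}

Let \(M\) be admissible and \(\Gamma=\pi_1M\). A subgroup \(A\le\Gamma\) is a \emph{virtual retract} if a finite index subgroup of \(\Gamma\) contains \(A\) and retracts onto it. A retraction makes the inclusion injective on homology, which is how Bergeron, Haglund and Wise \cite{BHW} produce homology classes in finite coverings. We will use the following results. Recall that the quasiconvex subgroups of \(\Gamma\) are the convex cocompact ones.

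\begin{enumerate}[(R1)]
\item \emph{Every quasiconvex subgroup of \(\Gamma\) is a virtual retract.} In the arithmetic case this is proved in \cite{BHW}. For \(n=3\) it follows from Agol's theorem \cite{Agol} and from Haglund--Wise \cite[Section~7]{HW}. As \(\Gamma\) is residually finite, quasiconvex subgroups are in particular separable. By Scott's criterion \cite{Scott}, a compact subset of the covering associated with a separable subgroup embeds in an intermediate finite covering.
\item \emph{If \(n=3\), any two distinct points of \(\partial\Hyp^3\) are separated by the limit set of a quasi-Fuchsian closed surface subgroup of \(\Gamma\).} This is due to Kahn and Markovic \cite{KM}, see \cite[Section~5]{BW}.
\item \emph{The intersection of two quasiconvex subgroups is quasiconvex, and its limit set is the intersection of the two limit sets} (Susskind--Swarup \cite{SS}).
\item \emph{If \(A\) is a quasiconvex subgroup of infinite index in a nonelementary torsion-free hyperbolic group, there is \(g\ne1\) such that \(\langle A,g\rangle=A*\langle g\rangle\) and this group is quasiconvex} (Arzhantseva \cite{Arzhantseva}).
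\item \emph{For quasiconvex \(A,B\le\Gamma\) with \(C=A\cap B\) there is a finite subset of \(\Gamma\setminus C\) with the following property. If finite index subgroups \(A'\le A\) and \(B'\le B\) contain \(C\) and miss this subset, then \(\langle A',B'\rangle=A'*_CB'\) and this group is quasiconvex} (Gitik \cite[Theorem~1]{Gitik}).
\end{enumerate}

The plan is to retract onto the union of \(k\) hypersurfaces and a closed \((p+1)\)-manifold which they cut in two. Either half provides the relation in Definition~\ref{def:cut}.

\begin{proof}[Proof of Theorem~\ref{thm:existence}]
We may replace \(M\) by a finite covering, so we assume it is oriented.

\emph{Step 1: the hypersurface.} If \(n=3\), let \(A\) be an orientable quasi-Fuchsian closed surface subgroup. If \(n\ge4\), diagonalize the quadratic form over its field, in coordinates \(x_0,\ldots,x_n\) with \(x_0\) the negative direction. Every subspace of \(\Hyp^n\) given by the vanishing of some of \(x_1,\ldots,x_n\) has a cocompact stabilizer in \(\Gamma\). Let \(A\) be the orientation preserving stabilizer of \(\{x_n=0\}\). In both cases \(A\) is quasiconvex and \(\Hyp^n/A\cong\Sigma\times\R\) for a closed oriented aspherical manifold \(\Sigma\). By (R1) we may assume that \(\Sigma\) embeds in \(M\). Below we will replace \(A\) by finite index subgroups, and \(S\) will always denote the corresponding covering of \(\Sigma\).

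\emph{Step 2: a second manifold for \(p\ge1\).} If \(n\ge4\), let \(B\) be the orientation preserving stabilizer of the \((p+1)\)-plane \(\{x_{p+1}=\cdots=x_{n-1}=0\}\). If \(n=3\), so that \(p=1\), use (R2) to find an orientable quasi-Fuchsian closed surface subgroup \(B\) whose limit set separates two points of the limit set of \(A\). In both cases \(B\) is quasiconvex and is the fundamental group of a closed oriented hyperbolic \((p+1)\)-manifold \(T\).

By (R3) the group \(C=A\cap B\) is quasiconvex, nontrivial and of infinite index in \(B\). The corresponding covering of \(T\) deformation retracts onto a compact \((p+1)\)-dimensional submanifold \(N\) with nonempty boundary. For \(n\ge4\) it is an interval bundle over a closed totally geodesic \(p\)-manifold \(Z\). For \(n=3\) it is a surface other than a disk. If \(\partial N\) is connected, then in both cases \(N\) has a connected double covering with two boundary components. By separability the associated subgroup of \(C\) has the form \(C\cap\Gamma'\) for a finite index subgroup \(\Gamma'\le\Gamma\), and we intersect \(A\) and \(B\) with \(\Gamma'\). So we may assume that \(\partial N\) has \(b\ge2\) components. For \(n\ge4\) this means that \(N\cong Z\times[0,1]\).

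Next we pass to finite index subgroups of \(A\) and \(B\) containing \(C\) to achieve the following.
\begin{enumerate}[(1)]
\item Both \(A\) and \(B\) retract onto \(C\).
\item The manifold \(N\) embeds in \(T\), and for \(n\ge4\) the manifold \(Z\) embeds in \(S\).
\item There are \(b\) linearly independent homomorphisms \(B\to\Z\) which vanish on \(C\).
\item The group \(G=\langle A,B\rangle\) equals \(A*_CB\) and is quasiconvex.
\end{enumerate}
Properties (1) and (2) come from (R1). For (3), apply (R4) \(b\) times within \(B\). This is possible because \(B\) is one-ended, so that a nontrivial free product has infinite index in it. We obtain a quasiconvex free product of \(C\) and a free group of rank \(b\), onto which we retract by (R1). Properties (1)--(3) pass to further finite index subgroups containing \(C\). So we can finally arrange (4) by (R5) and the separability of \(C\).

\emph{Step 3: the case \(p=0\).} Take \(g\) as in (R4) and put \(B=\langle g\rangle\), \(C=1\) and \(G=A*B\). Let \(T\) be a circle and \(N\subset T\) an arc. Then (1) and (4) hold and \(\partial N\) is disconnected.

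\emph{Step 4: the manifold \(M_0\) and the class \(c\).} By (R1) a finite index subgroup \(\Gamma_0\le\Gamma\) retracts onto \(G\). Put \(M_0=\Hyp^n/\Gamma_0\). The retraction \(B\to C\) extends to a retraction \(G\to A\), so \(\Gamma_0\) retracts onto \(A\) as well. On the torsion-free group \(\pi_1\Sigma\cap\Gamma_0\) this retraction has finite, hence trivial, kernel, because \(A\) has finite index. Thus \(\pi_1\Sigma\cap\Gamma_0=A\), and \(S\) embeds in \(M_0\) as a component of the preimage of \(\Sigma\).

Choose a map \(N\to S\) inducing the inclusion \(C\le A\). It is injective on homology by (1). Let \(\partial_0\) be a component of \(\partial N\). As \(\partial N\) is disconnected, \([\partial_0]\ne0\) in \(H_p(N)\), and we let \(c\in H_p(S)\) be its image. Suppose \(2p=n-1\). For \(n=3\) we have \(c\cdot c=0\) by skew-symmetry. For \(n\ge4\) we have \(c=\pm[Z]\), and \(c\cdot c\) is the Euler number of the normal bundle of \(Z\) in \(S\). It vanishes because the normal connection of a totally geodesic submanifold of a hyperbolic manifold is metric and flat. This proves (iii).

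\emph{Step 5: the manifold \(M_1\).} Let \(N'\) be the closure of \(T\setminus N\). By (1) the map \(H_p(N)\to H_p(T)\) is injective, and \(H_{p+1}(N)=0\). Hence \(H_{p+1}(N',\partial N')=H_{p+1}(T,N)=\R\), so \(N'\) is connected. The class \(\varepsilon_1\in H^1(T;\Z/2)\) dual to \(\partial_0\) is therefore nonzero, and it vanishes on \(N\) and on \(N'\). For \(k=2\) put \(\varepsilon=\varepsilon_1\).

For \(k=4\) note that, by Mayer--Vietoris, the classes in \(H^1(T;\Z/2)\) which vanish on both \(N\) and \(N'\) form a space of dimension \(b-1\). By (3), those which vanish on \(N\) form a space of dimension at least \(b\). Choose \(\varepsilon_2\) vanishing on \(N\) but not on \(N'\) and put \(\varepsilon=(\varepsilon_1,\varepsilon_2)\).

In both cases \(\varepsilon\) maps \(B\) onto a group of order \(k\) and is trivial on \(C\). Extend it trivially over \(A\) to \(G\), and to \(\Gamma_0\) by the retraction. Let \(M_1\to M_0\) be the associated \(k\)-sheeted covering. The preimage of \(S\) consists of \(k\) lifts \(S_1,\ldots,S_k\).

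\emph{Step 6: the kernels.} The double mapping cylinder \(Y\) of \(S\leftarrow N\to T\) is aspherical with fundamental group \(G\). Its covering \(Y_1\) defined by \(\varepsilon\) consists of a connected covering \(T_1\) of \(T\), which contains \(k\) lifts \(N_i\) of \(N\), and of the manifolds \(S_i\) attached to these. The retraction \(\Gamma_0\to G\) restricts to a retraction \(\pi_1M_1\to\pi_1Y_1\), so the natural map \(Y_1\to M_1\) is injective on homology. The Mayer--Vietoris sequence of \(Y_1\) now shows that \(\ker\iota_j\) is the image of
\[ K_j=\ker\Bigl(\bigoplus\nolimits_iH_j(N_i)\longrightarrow H_j(T_1)\Bigr). \]
For \(j>p\) we have \(H_j(N)=0\), which proves (i).

The preimage of \(N'\) in \(T_1\) has exactly two components, one over each lift of \(N'\) to the double covering defined by \(\varepsilon_1\). By the exact sequence of the pair \((T_1,\bigcup_iN_i)\), the space \(K_p\) is spanned by the boundary of either one. Such a component meets half of the \(N_i\) in a copy of \(\partial_0\) and the other half in a copy of \(\partial N\setminus\partial_0\), which is homologous to \(-\partial_0\) in \(N\). After renumbering we obtain (ii).
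\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

To prove Theorem~\ref{thm:realization} it remains to simplify the Alexander matrices. All linear maps below have norm \(\lesssim1\). For such maps \(\sigma(F\oplus F')\asymp\min\{\sigma(F),\sigma(F')\}\). Moreover, \(\sigma\) changes only by a bounded factor under composition with isomorphisms whose inverses also have norm \(\lesssim1\).

\begin{lemma}\label{lem:elimination}
Let \((F_1,F_2)\colon V\to V_1\oplus V_2\) have norm \(\lesssim1\), and suppose that \(F_2\) has a right inverse \(R\) of norm \(\lesssim1\). Then \(\sigma((F_1,F_2))\asymp\sigma(F_1|_{\ker F_2})\).
\end{lemma}

\begin{proof}
Precompose with \(\ker F_2\oplus V_2\to V\), \((u,w)\mapsto u+Rw\), and postcompose with \((w_1,w_2)\mapsto(w_1-F_1Rw_2,w_2)\). The result is \(F_1|_{\ker F_2}\oplus\mathrm{id}\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:realization}]
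Suppose all wires have length at most \(L\), where \(L\ge2\). The eigenvalues of the orthogonal map \(P\) are roots of unity of order at most \(L\). Hence
\begin{equation}\label{eq:polygon}
\sigma(P-1)\ge\min\{1,2\sin(\pi/L)\}.
\end{equation}
For \(p<j<n-1-p\), Lemma~\ref{lem:boundary} says that \(\Phi_j\) is a fixed surjection, applied to each copy of \(X\), followed by a direct sum of copies of \(P-1\). So \(\sigma(\Phi_j)\asymp1\), and Proposition~\ref{prop:alexander} gives the second assertion.

We turn to degree \(p\). Let \(Q\) be the orthogonal projection of \(\R^\Pi\) onto \(\ker(P-1)\), the space of functions which are constant on wires. By \eqref{eq:polygon} the map \(P-1\colon\R^\Pi\to\ker Q\) has a right inverse of norm \(\lesssim1\). So does the alternating sum
\[ \Theta\colon\R^\Pi\to\R^E,\qquad(\Theta y)(e)=\sum_i(-1)^{i-1}y(e,i). \]
Let \(J_0\) be the restriction of \(\Theta\) to \(\im Q\). It differs from \(J\) only in that the wires are weighted by their lengths, so \(\sigma(J_0)\asymp\sigma(J)\). Its transpose is \(J_0^\top=Q\Theta^\top\).

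Choose a basis of \(H^p(S)\) consisting of a class \(c^*\) with \(c^*(c)=1\) and of classes which vanish on \(c\). In case (b) of Lemma~\ref{lem:boundary} let \(f\) be one of the latter. The map \(\Phi_p\) factors through \((r^-,r^+)\), so we may regard it as defined on the image described in that lemma, tensored with \(\R^E\). Each basis vector other than \(c^*\) and \(f\) then splits off a copy of \(P-1\), which we discard.

In case (a) we are left with the restriction of \(P-1\) to \(\ker\Theta\). Two applications of Lemma~\ref{lem:elimination} give
\[ \sigma(\Phi_p)\asymp\sigma((P-1,\Theta))\asymp\sigma(J_0). \]

In case (b) let \(y,z\in\R^\Pi\) be the coefficients of \(c^*\) and \(f\) in \(r^-\alpha\), and let \(v\in\R^E\) record the jumps. These variables are subject only to \(\Theta y=tv\), and \(r^+\alpha=r^-\alpha+f\otimes\Theta^\top v\). The \(c^*\)- and \(f\)-components of \(\Phi_p\alpha\) are \((P-1)y\) and \((P-1)z+P\Theta^\top v\). By Lemma~\ref{lem:elimination} we may drop the constraint if we add \(\Theta y-tv\) as a component. We also split the \(f\)-component along \(\im Q\oplus\ker Q\), using \(QP=Q\). We arrive at
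\[ (y,z,v)\longmapsto\bigl(\Theta y-tv,\ \ J_0^\top v,\ \ (P-1)y,\ \ (P-1)z+(1-Q)P\Theta^\top v\bigr). \]
The last two components form a map to \(\ker Q\oplus\ker Q\) with a right inverse of norm \(\lesssim1\). Its kernel is parametrized, with bounded distortion, by \((y,Qz,v)\in\im Q\oplus\im Q\oplus\R^E\), and the first two components do not depend on \(z\). Lemma~\ref{lem:elimination} thus shows
\[ \sigma(\Phi_p)\asymp\sigma\begin{pmatrix}J_0&-t\\0&J_0^\top\end{pmatrix}. \]
In a singular value decomposition of \(J_0\), this matrix is a direct sum of zero maps, of multiplications by \(-t\), and of one block \(\left(\begin{smallmatrix}s&-t\\0&s\end{smallmatrix}\right)\) for each positive singular value \(s\lesssim 1\) of \(J_0\). The smaller singular value of such a block is \(s\) if \(t=0\). If \(t\ne0\) it is \(\asymp s^2\), since the determinant is \(s^2\) and the norm is \(\asymp1\).

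So \(\sigma(\Phi_p)\asymp\sigma(J)^a\), where \(a=2\) in case (b) with \(t\ne0\) and \(a=1\) otherwise. Proposition~\ref{prop:alexander} completes the proof.
\end{proof}

We feed a well-known family of expanders into the theorem. The group \(\mathrm{PSL}_2(\Z)\) acts properly and cocompactly on the cubic tree. Its principal congruence subgroups of level \(2,4,8,\ldots\) are torsion-free and have trivial intersection, and their successive quotients are \(2\)-groups. Refine this chain to one in which all indices are two, and form the quotients of the tree. We get connected cubic graphs
\[ \G_1\longleftarrow\G_2\longleftarrow\G_3\longleftarrow\cdots, \]
each a double covering of the one before, whose girths tend to infinity. By Selberg's theorem they are expanders \cite[Chapter~4]{Lubotzky}: there is \(\kappa>0\) such that their incidence matrices satisfy
\begin{equation}\label{eq:expander}
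\sigma(J)\ge\kappa.
\end{equation}
We choose edge directions and cyclic orders on \(\G_1\) and lift them to all \(\G_m\).

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take a cut system of level zero with two ports and put \(M^{(m)}=M_{\G_m}\). These manifolds are connected and form a tower of double coverings. All wires have length three. By Theorem~\ref{thm:realization} and \eqref{eq:expander}, the numbers \(\lambda_j(M^{(m)})\) with \(0\le j\le n-2\) have a positive lower bound. Finally \(\lambda_{n-1}=\lambda_0\).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:slow}]
Start with \(M^{(0)}=M\). By residual finiteness, \(M^{(i-1)}\) has a connected finite covering of injectivity radius at least \(i\), and this covering is admissible. By Theorem~\ref{thm:main} it has connected coverings of arbitrarily large volume with \(\lambda\ge\delta_i\) for some \(\delta_i>0\). Let \(M^{(i)}\) be one of them with \(\varphi(\vol M^{(i)})\ge1/\delta_i\).
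\end{proof}

\section{Spectral gaps in the zoo of coverings}\label{sec:zoo}

Other choices of \(J\) give the remaining results. Since all \(M_P\) are oriented, we may assume \(p\le\frac{n-1}{2}\) throughout.

\begin{proof}[Proof of Theorem~\ref{thm:exponential}]
Take a cut system of level \(p\) with four ports. For \(\ell\ge1\) consider unknowns \(y_j,u_j\) with \(-\ell\le j\le\ell\). For \(j\ne0\) let \(j'\) be the neighbor of \(j\) which is closer to zero, and impose
\[ y_j-y_{j'}+u_{j'}-y_{j'}=0,\qquad u_j-u_{j'}+y_{j'}-u_{j'}=0. \]
Each unknown occurs at most six times. The manifold \(M_P\) is connected and has volume \(4\ell\vol M_1\).

Every solution satisfies \(y_j-u_j=3(y_{j'}-u_{j'})\), hence \(y_\ell-u_\ell-y_{-\ell}+u_{-\ell}=0\). So the vector with \(y_j=-u_j=3^j\) for \(j\ge0\) and \(y_j=u_j=0\) for \(j<0\) has distance at least \(3^\ell\) from \(\ker J\). It violates only the two equations with \(j=-1\), each by \(\pm3\). Therefore \(\sigma(J)\le3\sqrt2\cdot3^{-\ell}\), and Theorem~\ref{thm:realization} gives \(\lambda_p(M_P)\lesssim9^{-\ell}\).
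\end{proof}

For Theorem~\ref{thm:interval} we move from a good double covering to a disconnected one by changing one edge at a time. We borrow this strategy from Alon and Wei \cite{AW} and from Magee \cite{Magee}. For forms there is the additional danger that a small eigenvalue appears suddenly next to the large space of harmonic forms. The two-sided estimate in Theorem~\ref{thm:realization} will rule this out.

Fix a cut system of level \(p\) with two ports. By Theorem~\ref{thm:realization} and \eqref{eq:expander} there is \(\lambda_*>0\) with \(\lambda_p(M_{\G_m})\ge\lambda_*\) for all \(m\). Let \(\G=\G_m\). A \emph{signing} \(s\colon E\to\{\pm1\}\) of its edges defines a double covering \(\G_s\), in which the two sheets are interchanged at the port \((e,1)\) if \(s(e)=-1\). Every double covering of \(\G\) arises in this way. The forms on \(M_{\G_s}\) split into forms on \(M_\G\) and forms on \(M_\G\) with values in a flat real line bundle \(\Lb_s\). We call two signings \emph{adjacent} if they differ on a single edge.

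\begin{lemma}\label{lem:transplant}
Let \(0<\delta\le\tau<\lambda_*\) and \(\varepsilon>0\). If \(m\) is large enough and \(s,s'\) are adjacent, then every eigenvalue \(\nu\in[\delta,\tau]\) on coexact \(\Lb_{s'}\)-valued \(p\)-forms lies within \(\varepsilon\) of an eigenvalue on coexact \(\Lb_s\)-valued \(p\)-forms.
\end{lemma}

\begin{proof}
Let \(s\) and \(s'\) differ on \(e\). The two bundles agree away from the two gluing hypersurfaces at the port \((e,1)\). Let \(K\) be the union of their collars. Its diameter is bounded independently of \(m\). Let \(\alpha\) be a coexact \(\Lb_{s'}\)-valued eigenform of norm one with eigenvalue \(\nu\). We first show that \(\alpha\) is small on \(K\).

Let \(0<\varepsilon'<\frac12\). Functions with compactly supported Fourier transform are dense in the Schwartz space. So there is a real even Schwartz function \(\psi\), with Fourier transform supported in some interval \([-R,R]\), such that \(h(x)=x\psi(\sqrt x)\) satisfies \(h\ge1\) on \([\delta,\tau]\) and \(|h|\le\varepsilon'\) on \([\lambda_*,\infty)\). The bounded self-adjoint operator \(\mathcal T=\psi(\sqrt\Delta)\,d^*d\) vanishes on closed forms and equals \(h(\Delta)\) on coexact forms. On untwisted \(p\)-forms on \(M_\G\) it has norm at most \(\varepsilon'\).

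The \((R+1)\)-neighborhood of \(K\) only meets copies of \(X\) whose edges lie within bounded distance of \(e\). For large \(m\) these edges lie in a tree, so \(\Lb_{s'}\) is trivial on this neighborhood. By finite propagation speed \cite{CGT}, the twisted and the untwisted operator \(\mathcal T\) therefore agree on forms \(\beta\) supported in the interior of \(K\). For such \(\beta\) we obtain
\[ |\langle\alpha,\beta\rangle|\le|\langle\mathcal T\alpha,\beta\rangle|=|\langle\alpha,\mathcal T\beta\rangle|\le\varepsilon'\|\beta\|. \]
Hence the restriction of \(\alpha\) to \(K\) has norm at most \(\varepsilon'\).

Let \(\chi_K\) equal the function \(\chi\) from the proof of Proposition~\ref{prop:alexander} on \(K\) and zero elsewhere. We can view \(\alpha'=(1-\chi_K)\alpha\) as an \(\Lb_s\)-valued form, and \(\|\alpha'\|\ge\frac12\). The form \((d^*d-\nu)\alpha'\) is supported in the support of \(d\chi_K\), where it is pointwise \(\lesssim|\alpha|+|\nabla\alpha|\). Interior elliptic estimates on \(K\) for the equation \(\Delta\alpha=\nu\alpha\) bound its norm by a constant times \(\varepsilon'\). So \(d^*d\) has an eigenvalue on \(\Lb_s\)-valued \(p\)-forms at distance \(\lesssim\varepsilon'\) from \(\nu\). For small \(\varepsilon'\) this distance is less than \(\min\{\varepsilon,\delta\}\). The eigenvalue is then positive and belongs to a coexact form.
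\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:interval}]
By a diagonal argument it suffices to treat \(0<\tau<\lambda_*\). Given \(\varepsilon>0\), we find for all large \(m\) a signing \(s\) of \(\G=\G_m\) such that \(\G_s\) is connected and \(\tau\le\lambda_p(M_{\G_s})\le\tau+\varepsilon\).

The incidence matrix of \(\G_s\) is orthogonally equivalent to \(J\oplus J_s\), where \(J\) belongs to \(\G\) and \((J_sy)(e)=s(e)y([e,1])-y([e,2])\). Put \(\mu(s)=\min_{\|y\|=1}\|J_sy\|\). Then \(\G_s\) is connected if and only if \(\mu(s)>0\). In this case Theorem~\ref{thm:realization} and \eqref{eq:expander} give
\begin{equation}\label{eq:signed}
\lambda_p(M_{\G_s})\asymp\mu(s)^{2a}.
\end{equation}

Let \(q\) be the number of vertices of \(\G\). For adjacent \(s,s'\) we claim that
\begin{equation}\label{eq:adjacent}
\mu(s)\le(1+2/\kappa)\,\mu(s')+2q^{-1/2}.
\end{equation}
To see this, let \(y\) be a unit vector with \(\|J_{s'}y\|=\mu(s')\). Its pointwise absolute value satisfies \(\|J|y|\|\le\mu(s')\), so it lies within \(\mu(s')/\kappa\) of its mean value. Thus all entries of \(y\) are bounded by \(q^{-1/2}+\mu(s')/\kappa\). The vectors \(J_sy\) and \(J_{s'}y\) differ in one coordinate, by twice an entry of \(y\). This proves the claim.

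Call \(s\) \emph{good} if \(\mu(s)>0\) and \(\lambda_p(M_{\G_s})\ge\tau\). A signing which defines \(\G_{m+1}\) is good, and the constant signing \(+1\) is not. So there is a good signing \(s\) adjacent to a signing \(s'\) which is not good. By \eqref{eq:signed}, \(\mu(s)\) has a positive lower bound independent of \(m\). By \eqref{eq:adjacent} the same is true of \(\mu(s')\) once \(m\) is large. Using \eqref{eq:signed} again, we find \(\delta>0\) independent of \(m\) such that
\[ \delta\le\lambda_p(M_{\G_{s'}})<\tau. \]
As \(\tau<\lambda_*\le\lambda_p(M_\G)\), this eigenvalue belongs to an \(\Lb_{s'}\)-valued form. Lemma~\ref{lem:transplant} now shows \(\lambda_p(M_{\G_s})\le\tau+\varepsilon\) for large \(m\).
\end{proof}

Finally, the Diophantine behavior found for knots reappears over every admissible manifold. For a knot \(K\) with reduced Alexander polynomial \(\Lambda\), let \(\sigma_m(K)\) be the smallest positive singular value of the second cellular differential of the \(m\)-fold cyclic covering of its exterior.

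\begin{proposition}\label{prop:knots}
Let \(M\) be admissible, let \(1\le p\le n-2\), and suppose that \(\Lambda\) has a root on the unit circle. There are \(a\in\{1,2\}\), a connected finite covering \(M'\to M\) and an epimorphism \(\pi_1M'\to\Z\) whose \(m\)-fold cyclic coverings \(M'_m\) satisfy \(\lambda_p(M'_m)\asymp\sigma_m(K)^{2a}\) as \(m\to\infty\).
\end{proposition}

\begin{proof}
Take a cut system of level \(p\) with four ports. Write
\[ (z-1)\Lambda(z)=\sum_{i=1}^r(z^{a_i}-z^{b_i}), \]
adding cancelling terms so that \(a_1=1\) and \(b_1=0\). For \(j\in\Z\) introduce unknowns \(y_j,u_{j,1},\ldots,u_{j,r-1}\), put \(u_{j,0}=u_{j,r}=y_j\), and impose
\[ u_{j,i-1}-u_{j,i}+y_{j+a_i}-y_{j+b_i}=0\qquad(1\le i\le r). \]
With shift invariant cyclic orders, this infinite system defines a connected manifold with a free cocompact \(\Z\)-action. Let \(M'_m\) be its quotient by \(m\Z\), and let \(M'=M'_1\). The matrix of the system is equivalent over \(\Z[z^{\pm1}]\) to the diagonal matrix with entries \(1,\ldots,1,(z-1)\Lambda\). So for \(M'_m\) the number \(\sigma(J)\) is comparable to the smallest nonzero value of \(|(\zeta-1)\Lambda(\zeta)|\) with \(\zeta^m=1\).

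By \cite[Section~5]{Kammeyer}, the smallest nonzero value of \(|\Lambda(\zeta)|\) is comparable to \(\sigma_m(K)\) and is \(\lesssim1/m\). Since \(\Lambda(1)\ne0\), we get \(\sigma(J)\asymp\min\{1/m,\sigma_m(K)\}\asymp\sigma_m(K)\). Now apply Theorem~\ref{thm:realization}.
\end{proof}

For a knot of shrinkage type III in the sense of \cite{Kammeyer}, such as \(5_2\), the sequence \(\log\lambda_p(M'_m)/\log m\) is therefore bounded but has no limit.

We end with some questions. Our construction needs a hypersurface whose fundamental group is a virtual retract, and it makes no attempt to respect the symmetries of the intermediate coverings.
\begin{itemize}
\item \emph{Does Theorem~\ref{thm:main} hold for all closed hyperbolic manifolds?}
\item \emph{Can the coverings in Theorem~\ref{thm:main} be chosen regular over \(M\)?}
\end{itemize}
The gap is also paid for with many harmonic forms. In even dimensions the Euler characteristic makes this unavoidable.
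\begin{itemize}
\item \emph{For odd \(n\ge5\), is there an infinite family of closed hyperbolic \(n\)-manifolds with bounded Betti numbers and a uniform gap in all degrees?}
\end{itemize}

\end{document}
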